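\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Horn's inequalities on root systems]{Horn's inequalities for Jacobi polynomials and hypergeometric functions on root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

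\begin{abstract}
Horn's inequalities and their analogues restrict the irreducible characters which can occur in a product of two such characters. We prove that they hold for the Jacobi and Macdonald polynomials of every reduced root system, for all values of the parameters, and that they bound the support of the product formula for the Heckman--Opdam hypergeometric functions. In type $A$ this proves Stanley's conjecture that a Littlewood--Richardson coefficient for Jack polynomials vanishes exactly when the classical one does. We also prove that, when the classical coefficient is $1$, the Jack coefficient is a product of linear factors. This gives Stanley's positivity conjecture in that case.
\end{abstract}

\maketitle

\section*{Introduction}

The Littlewood--Richardson coefficients are defined by the expansion $s_\mu s_\nu=\sum_\lambda c^\lambda_{\mu\nu}s_\lambda$ of a product of Schur functions. Their support was determined by Klyachko, Knutson, Tao and Woodward \cite{Kl,KT,KTW}; see also \cite{Fu}.

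\begin{Thm}\label{thm:classical}
Let $\lambda,\mu,\nu$ be partitions with at most $N$ parts.
\begin{enumerate}
\item[(a)] $c^\lambda_{\mu\nu}\neq0$ if and only if there are Hermitian $N\times N$ matrices with spectra $\mu$ and $\nu$ whose sum has spectrum $\lambda$. These triples of spectra form a cone, described by a trace identity and Horn's linear inequalities.
\item[(b)] If $c^\lambda_{\mu\nu}=1$, then $c^{m\lambda}_{m\mu,m\nu}=1$ for all $m\geq1$.
\end{enumerate}
\end{Thm}

There is a similar cone $\cH$ for every root system \cite{BS}. Kapovich, Leeb and Millson \cite{KLM} showed that it also describes the side lengths of triangles in symmetric spaces and Euclidean buildings. It therefore bounds the support of the product formula for spherical functions, and that of the structure constants of Hall--Littlewood polynomials.

The Jacobi polynomials and hypergeometric functions of Heckman and Opdam interpolate the spherical functions of the compact and noncompact symmetric spaces. One would like to know which parts of the geometric theory survive for arbitrary multiplicities, where there is no group. \'Olafsson and Pasquale \cite{OP} answered this for the interpolation of Jacobi series given by Ramanujan's Master theorem. Here we consider multiplication.

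In type $A$ the Jacobi polynomials are the Jack polynomials $J_\lambda$ with parameter $\alpha$. Set $g^\lambda_{\mu\nu}(\alpha)=\inner{J_\mu J_\nu}{J_\lambda}$. In 1989 Stanley \cite[Conjectures 8.3--8.5]{St} made three conjectures:
\begin{enumerate}
\item[(S1)] $g^\lambda_{\mu\nu}$ is a polynomial with nonnegative integer coefficients;
\item[(S2)] $g^\lambda_{\mu\nu}\neq0$ if and only if $c^\lambda_{\mu\nu}\neq0$;
\item[(S3)] if $c^\lambda_{\mu\nu}=1$, then $g^\lambda_{\mu\nu}$ is a product of linear factors, and these are upper or lower hook lengths of the boxes of $\lambda,\mu,\nu$.
\end{enumerate}
Knop and Sahi \cite{KS} proved that $g^\lambda_{\mu\nu}\in\Z[\alpha]$. Beyond this, the results known to us concern special families of triples, such as the Pieri case \cite{St}, rectangular shapes \cite{CJ} and partitions with three parts \cite{Na}; see also \cite{AM,MW}.

We prove that the structure constants of the Jacobi and Macdonald polynomials of any reduced root system vanish outside $\cH$, and that the hypergeometric product formula is supported in $\cH$ (Theorem \ref{thm:main}). This yields (S2). We then prove the factorization asserted in (S3), and hence (S1) for all triples with $c^\lambda_{\mu\nu}\leq1$ (Theorem \ref{thm:Stanley}). Both (S2) and the factorization are also obtained for Macdonald polynomials. We do not prove (S1) when $c^\lambda_{\mu\nu}\geq2$, we do not identify the linear factors with hook lengths, and we do not treat nonreduced root systems.

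By rationality it is enough to work with integral multiplicities. For these, Chalykh's Baker--Akhiezer functions provide a substitute for Weyl's character formula (Section \ref{sec:BA}). A structure constant then becomes a value of a piecewise constant function $\Theta$, which can jump only at points of $\cH$ (Section \ref{sec:Theta}). This scheme is modelled on the wall-crossing proofs that quantization commutes with reduction, in particular \cite{SV}. Our point is that it works without an underlying manifold and with poles of any order. The theorems are stated in Section \ref{sec:statement}, and the first is proved in Section \ref{sec:proof1}. In Section \ref{sec:facet} we compute the jump of $\Theta$ across a facet of $\cH$ in type $A$. This extends the factorization rule of \cite{KTT,DW} to Macdonald polynomials. The second theorem follows in Section \ref{sec:proof2}, where we use stable decompositions as in \cite{DW} and alternate reduction with transposition, an idea that appears in \cite{BCDLT}. Section \ref{sec:examples} contains two examples.

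\section{Notation and preliminaries}

\subsection{Root systems}
Let $R$ be a reduced crystallographic root system spanning a Euclidean space $\fa$, with Weyl group $W$. Fix positive roots $R^+$, with chamber $C_0$. Let $P$ be the weight lattice and $P^+$ the set of dominant weights. For a $W$-invariant function $k$ on $R$ set
\[
\rho_k=\tfrac12\sum_{\beta\in R^+}k_\beta\beta,\qquad h_k(\xi)=\tfrac12\sum_{\beta\in R^+}k_\beta|\inner\beta\xi|\quad(\xi\in\fa).
\]
In the notation of \cite{OP}, $\Sigma=R/2$ and $m=2k$.

An \emph{edge} is a unit vector $\xi$ on an extreme ray of a closed Weyl chamber. The root system $R_\xi=R\cap\xi^\perp$ spans $\xi^\perp$. We denote its Weyl group by $W_\xi$, and the orthogonal projection onto $\xi^\perp$ by $p_\xi$. For $a\in\fa^3$ and $w\in W^3$ we write
\[
wa=(w_1a_1,w_2a_2,w_3a_3),\qquad \sigma_w(a)=w_1a_1+w_2a_2+w_3a_3 .
\]

\subsection{Macdonald and Jacobi polynomials}
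Let $0<q<1$, $k>0$ and $t_\beta=q^{k_\beta}$. Set $\Delta=\prod_{\beta\in R}(e^\beta;q)_\infty/(t_\beta e^\beta;q)_\infty$, and let $\CT$ denote the constant term. Let $M_\mu$ be the orbit sum of $e^\mu$. The Macdonald polynomial $P_\mu$, $\mu\in P^+$, is $M_\mu$ plus a combination of the $M_\nu$ with $\nu<\mu$, and it is orthogonal to these $M_\nu$ for the weight $\Delta$. The $P_\mu$ are mutually orthogonal, and their coefficients are rational in $(q,t)$. As $q\to1$ with $k$ fixed, they tend to the Jacobi polynomials of $(R,k)$. See \cite{M2}. Write
\[
P_\mu P_\nu=\sum_\lambda f^\lambda_{\mu\nu}(q,t)P_\lambda .
\]
For $T=(\mu_1,\mu_2,\mu_3)\in(P^+)^3$ set
\[
\cI(T)=|W|^{-1}\CT\big[P_{\mu_1}P_{\mu_2}P_{\mu_3}\Delta\big],\qquad f_T=f^{\mu_3^*}_{\mu_1\mu_2},
\]
where $\mu^*$ is the dominant element of $-W\mu$. Then $\cI(T)=f_T\|P_{\mu_3}\|^2$, with $\|P_\mu\|^2=|W|^{-1}\CT[P_\mu\overline{P_\mu}\Delta]$.

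\subsection{Hypergeometric functions}
Let $F_\lambda$ be the hypergeometric function of the dual system $(R^\vee,k)$, and let $\rho_k^\vee=\frac12\sum_{\beta>0}k_\beta\beta^\vee$. We recall some facts from \cite{HS,Op}. The function $F_\lambda(x)=F_{-\lambda}(-x)$ is entire in $\lambda$, and $|F_\lambda(x)|\leq Ce^{|x||\mathrm{Re}\,\lambda|}$. If $\lambda$ is a dominant weight of $R^\vee$, then $F_{\lambda+\rho_k^\vee}$ is the Jacobi polynomial, normalized to be $1$ at the origin. The hypergeometric Fourier transform $\widehat f(\lambda)$ of $f\in C_c^\infty(\fa)^W$ is the integral of $fF_{-\lambda}$ against a fixed weight. It is rapidly decreasing on $i\fa$. Up to a constant, the Plancherel measure is
\[
d\omega(\lambda)=\prod_{\beta\in R^+}\Big|\frac{\Gamma(k_\beta+\inner\lambda\beta)}{\Gamma(\inner\lambda\beta)}\Big|^2d\lambda\qquad(\lambda\in i\fa).
\]
The generalized translation is
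\[
(\tau_xf)(y)=\int_{i\fa}\widehat f(\lambda)F_\lambda(x)F_\lambda(y)\,d\omega(\lambda).
\]
The distribution $f\mapsto(\tau_xf)(y)$ is the kernel of the product formula for $F_\lambda(x)F_\lambda(y)$.

\subsection{The Horn cone}
Let $K$ be a compact semisimple group with root system $R$, and regard $\fa$ as a subspace of $i\mathfrak k$. Define
\[
\cH=\{a\in\fa^3:\ X_1+X_2+X_3=0\text{ for some }X_j\in\mathrm{Ad}(K)a_j\}.
\]
This set is closed and $W^3$-invariant. The intersection $\cH^+=\cH\cap\overline{C_0}^{\,3}$ is a convex polyhedral cone \cite{BS}, and it is the same for $R$ and $R^\vee$ \cite{KLM}. Let $\cH_\xi$ be the corresponding set for $R_\xi$.

We call a pair $(\xi,w)$, consisting of an edge and an element of $W^3$, \emph{critical at} $a$ if
\[
\inner\xi{\sigma_w(a)}=0\quad\text{and}\quad p_\xi(wa)\in\cH_\xi .
\]
This means that $X_1+X_2+X_3=0$ for some $X_j$ conjugate to $w_ja_j$ under the centralizer of $\xi$. The point $a$ is \emph{critical} if some pair is critical at $a$. The critical points form a closed subset of $\cH$.

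\section{Baker--Akhiezer functions}\label{sec:BA}

In this section the $k_\beta$ are positive integers. Set
\[
D_\beta=\prod_{|j|<k_\beta}\big(q^{j/2}e^{\beta/2}-q^{-j/2}e^{-\beta/2}\big),\qquad D=\prod_{\beta>0}D_\beta,\qquad\delta=\prod_{\beta>0}(e^{\beta/2}-e^{-\beta/2}).
\]
Both $D$ and $\delta$ are $W$-antisymmetric, and $\Delta=\pm q^nD\delta$ for some $n$. We call a function of $q$ \emph{special} if it is $\pm q^{n/2}$ times a quotient of products of factors $1-q^m$, $m\geq1$.

Let $\mu\in P^+$ and $\wt\mu=\mu+\rho_k$. By a \emph{Baker--Akhiezer function of weight $\mu$} we mean an element $\psi\in\C[P]$ with the following properties.
\begin{enumerate}
\item[(i)] Its exponents lie in $\wt\mu+\conv(W\rho_{k-1})$ and are congruent modulo the root lattice. The coefficient at $\wt\mu+\rho_{k-1}$ is $1$.
\item[(ii)] For every root $\beta$, the difference $\psi-s_\beta\psi$ is divisible by $\prod_{|j|<k_\beta}(1-q^je^\beta)$.
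\end{enumerate}

\begin{Thm}[Chalykh \cite{Ch}; see also {\cite[\S3]{CE}}]\label{thm:Chalykh}
For each $\mu\in P^+$ there is a Baker--Akhiezer function of weight $\mu$ whose coefficient at $\wt\mu+w\rho_{k-1}$ is $b(w^{-1}\wt\mu)/b(\wt\mu)$ for all $w\in W$. Here
\[
b(x)=\prod_{\beta>0}\prod_{j=1}^{k_\beta-1}\big[\inner x{\beta^\vee}-j\big],\qquad[n]=q^{n/2}-q^{-n/2}.
\]
\end{Thm}

This is Chalykh's function for the multiplicity $k-1$ and the spectral parameter $\wt\mu$. Since $\inner{\wt\mu}{\beta^\vee}\geq k_\beta$ for $\beta>0$, its coefficients at the vertices are nonzero and special. The following formula is also due to Chalykh. We include the proof because we need it for every $\psi$ satisfying (i) and (ii).

\begin{Lemma}\label{lemma:Weyl}
If $\psi$ is a Baker--Akhiezer function of weight $\mu$, then $P_\mu=D^{-1}\sum_{w}\sgn(w)\,w\psi$. Moreover, $\|P_\mu\|^2$ is special.
\end{Lemma}
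\begin{proof}
By (ii), the right-hand side is an invariant Laurent polynomial. By (i), it is $M_\mu$ plus lower terms. Its inner product with $M_\nu$ is $\pm q^n\CT[\psi\delta\overline{M_\nu}]$. All exponents of $\psi\delta$ are $\geq\mu$, so this vanishes for $\nu<\mu$. For $\nu=\mu$ it is $\pm q^n$ times the coefficient of $\psi$ at $\wt\mu-\rho_{k-1}$. Theorem \ref{thm:Chalykh} now gives the last assertion.
\end{proof}

Fix a triple $T$, put $\wt T=(\wt\mu_1,\wt\mu_2,\wt\mu_3)$, and choose Baker--Akhiezer functions $\psi_j$ of weights $\mu_j$. For $w\in W^3$ set
\[
G_w=\Delta\prod_{j=1}^3\frac{\sgn(w_j)\,w_j\psi_j}{D}.
\]
Given a chamber $C$, expand $1/D$ in powers of the $e^{-\beta}$ with $\beta$ positive on $C$. Let $A(w,C)$ be $|W|^{-1}$ times the constant term of the resulting expansion of $G_w$.

We call a function $A(w,C)$ \emph{admissible} if it has the following property. Let $C,C'$ be adjacent chambers, separated by $\beta^\perp$. Then $\sum_w\big(A(w,C)-A(w,C')\big)=0$ whenever one component of $w$ is fixed and each of the other two runs over a coset $\{u,s_\beta u\}$.

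\begin{Lemma}\label{lemma:A}
\begin{enumerate}
\item[(a)] $\sum_wA(w,C)=\cI(T)$ for every chamber $C$.
\item[(b)] $A$ is admissible.
\item[(c)] If $\xi\in\overline C$, then every exponent $\nu$ in the expansion of $G_w$ satisfies
\[
\inner\xi\nu\leq\inner\xi{\sigma_w(\wt T)}-h_k(\xi).
\]
In particular, $A(w,C)=0$ if the right-hand side is negative.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (a) follows from Lemma \ref{lemma:Weyl}. In the sum of the $G_w$ occurring in (b), two of the three denominators $D_\beta$ cancel by (ii), and the third cancels against $\Delta$. The remaining roots have the same signs on $C$ and $C'$, so the two expansions agree. For (c), the degrees in the direction $\xi$ of $w_j\psi_j$, $1/D$ and $\Delta$ are at most $\inner\xi{w_j\wt\mu_j}+h_{k-1}(\xi)$, $-h_{2k-1}(\xi)$ and $h_{2k}(\xi)$, respectively.
\end{proof}

\section{The function $\Theta$}\label{sec:Theta}

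Let $C$ be a chamber, with simple roots $\beta_1,\dots,\beta_l$. For $x=\sum x_i\beta_i$ with all $x_i\neq0$ set
\[
\eta_C(x)=\prod_{i=1}^l\big(\mathbf 1[x_i>0]-\mathbf 1[\beta_i\notin R^+]\big).
\]
These signed characteristic functions of cones are familiar from \cite[\S6]{Ar}. The $x_i$ are positive multiples of the numbers $\inner\xi x$, where $\xi$ runs over the edges of $C$. In rank $0$ there is one chamber and $\eta=1$.

Let $\xi$ be an edge, and give $R_\xi$ the positive system $R_\xi\cap R^+$. For a chamber $B$ of $R_\xi$, let $B^\pm$ be the chamber of $R$ containing the points $\pm\xi+y$ with $y\in B$ small. These are all the chambers with edge $\pm\xi$.

\begin{Lemma}\label{lemma:eta}
\begin{enumerate}
\item[(a)] Let $x$ cross $\xi^\perp$ at a generic point, in the direction of $\xi$. Then $\eta_{B^\pm}$ jumps by $\pm\eta_B(x)$, and the other $\eta_C$ do not jump.
\item[(b)] If $\fa\neq0$, then $\sum_C\eta_C=0$.
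\item[(c)] If $\inner\xi x>0$ for all edges $\xi$ of $C$, then $\eta_C(x)$ is $1$ for $C=C_0$ and $0$ otherwise.
\end{enumerate}
\end{Lemma}
\begin{proof}
Parts (a) and (c) are read off from the definition. By (a), the sum in (b) is constant. Each of its terms vanishes outside the cone spanned by $R^+$.
\end{proof}

The hyperplanes $\inner\xi{\sigma_w(a)}=0$ in $\fa^3$, for edges $\xi$ and $w\in W^3$, will be called \emph{walls}. A point on no wall is \emph{generic}. For an admissible function $A$ and a generic point $a$ define
\[
\Theta_A(a)=\sum_{w\in W^3}\sum_C\eta_C(\sigma_w(a))\,A(w,C).
\]
Given $(\xi,w)$, the functions $A^\pm_{\xi,w}(u,B)=A(uw,B^\pm)$, $u\in W_\xi^3$, are admissible for $R_\xi$. Indeed, if $B,B'$ are adjacent, then $B^\pm,B'^\pm$ are adjacent across the same root hyperplane.

Suppose that $a$ lies on exactly one wall, and let $a^-,a^+$ be nearby generic points on its two sides. Lemma \ref{lemma:eta}(a) gives
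\begin{equation}\label{eq:jump}
\Theta_A(a^+)-\Theta_A(a^-)=\sum_{(\xi,w)}\big(\Theta_{A^+_{\xi,w}}-\Theta_{A^-_{\xi,w}}\big)\big(p_\xi(wa)\big).
\end{equation}
The sum is over the edges $\xi$ and the cosets $W_\xi^3w$ with $\inner\xi{\sigma_w(a^-)}<0<\inner\xi{\sigma_w(a^+)}$. The points $p_\xi(wa)$ are generic for $R_\xi$, since $a$ lies on no other wall.

\begin{Prop}\label{prop:Theta}
Let $A$ be admissible. Then only pairs which are critical at $a$ contribute to \eqref{eq:jump}, and $\Theta_A$ vanishes at all generic points outside $\cH$.
\end{Prop}
\begin{proof}
We use induction on the rank. In rank $0$ there is nothing to prove. The first assertion follows from the second one for the systems $R_\xi$. Since critical points lie in $\cH$, it shows that $\Theta_A$ is constant on the generic points of each component of $\fa^3\setminus\cH$.

Let $a\notin\cH$ be generic. After a small perturbation, $\inner\xi{a_j}\neq0$ for all edges $\xi$ and all $j$. Choose chambers $C_j$ with $a_j\in\overline{C_j}$. The set $\cH\cap\prod\overline{C_j}$ is a closed convex cone. Hence there is a linear form $\ell(y)=\sum\ell_j(y_j)$ which is $\leq0$ on this cone and positive at $a$. One of the $\ell_j(a_j)$ is positive, say $\ell_1(a_1)$. Then the ray $(sa_1,a_2,a_3)$, $s\geq1$, does not meet $\cH$. For large $s$ it follows that
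\[
\Theta_A(a)=\Theta_A(sa_1,a_2,a_3)=\sum_{w_1}\sum_C\eta_C(w_1a_1)\sum_{w_2,w_3}A(w,C).
\]
By admissibility the innermost sum does not depend on $C$. The expression therefore vanishes by Lemma \ref{lemma:eta}(b).
\end{proof}

From now on $\Theta$ denotes $\Theta_A$ for the function $A$ attached to $T$ in Section \ref{sec:BA}.

\begin{Lemma}\label{lemma:start}
\begin{enumerate}
\item[(a)] $\Theta(a)=\cI(T)$ for all generic $a$ near $\wt T$.
\item[(b)] A pair $(\xi,w)$ with $|\inner\xi{\sigma_w(\wt T)}|<h_k(\xi)$ does not contribute to \eqref{eq:jump}.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $a$ be near $\wt T$. If $\inner\xi{\sigma_w(a)}<0$ for an edge $\xi$ of $C$, then $A(w,C)=0$ by Lemma \ref{lemma:A}(c). So Lemma \ref{lemma:eta}(c) gives $\Theta(a)=\sum_wA(w,C_0)=\cI(T)$. In case (b), Lemma \ref{lemma:A}(c) applied to $\pm\xi$ shows that $A^\pm_{\xi,w}=0$.
\end{proof}

Nothing in this section depends on which positive system is used to define $\eta_C$.

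\section{Statement of the main theorems}\label{sec:statement}

\begin{Thm}[Horn's inequalities on root systems]\label{thm:main}
Let $R$ be a reduced root system.
\begin{enumerate}
\item[(a)] Let $\lambda,\mu,\nu\in P^+$ and suppose that $(\mu,\nu,-\lambda)\notin\cH$. Then $f^\lambda_{\mu\nu}(q,t)=0$ identically. In particular, for every positive multiplicity function, the Jacobi polynomial of weight $\lambda$ does not occur in the product of those of weights $\mu$ and $\nu$.
\item[(b)] For every positive multiplicity function and all $x,y\in\fa$, the distribution $f\mapsto(\tau_xf)(y)$ is supported in
\[
\cH(x,y)=\{z\in\fa:(x,y,-z)\in\cH\}.
\]
\end{enumerate}
\end{Thm}

No smaller closed cone will do in (a). Indeed, for $t=q$ the $P_\mu$ are the Weyl characters, and the support of their structure constants spans the cone \cite{BS}.

In type $A$ we index the polynomials by partitions. We call a rational function \emph{cyclotomic} if it is a finite product $\prod(1-q^mt^n)^{e_{mn}}$ with $m,n\geq0$, $(m,n)\neq(0,0)$ and $e_{mn}\in\Z$.

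\begin{Thm}\label{thm:Stanley}
Let $\lambda,\mu,\nu$ be partitions.
\begin{enumerate}
\item[(a)] The conditions $c^\lambda_{\mu\nu}=0$, $f^\lambda_{\mu\nu}(q,t)\equiv0$ and $g^\lambda_{\mu\nu}(\alpha)\equiv0$ are equivalent.
\item[(b)] If $c^\lambda_{\mu\nu}=1$, then $f^\lambda_{\mu\nu}(q,t)$ is cyclotomic. Moreover, $g^\lambda_{\mu\nu}(\alpha)$ is a product of factors $m\alpha+n$ with nonnegative integers $m,n$.
\end{enumerate}
\end{Thm}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

\subsection{The polynomials}
Let $k$ be integral. In this subsection we assume either that $k$ is constant, or that $R$ is irreducible and $k_{\rm short}\geq k_{\rm long}$. The next lemma is a form of the dimension estimate used in \cite{SV}.

\begin{Lemma}\label{lemma:count}
Suppose that $a\in C_0^3$ and that $(\xi,w)$ is critical at $a$. Then
\[
|\inner\xi{\sigma_w(\rho_k,\rho_k,\rho_k)}|\leq h_k(\xi).
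\]
\end{Lemma}
\begin{proof}
By linearity we may assume that $k$ is the characteristic function of the set $R'$ of all roots, or of all short roots. In both cases $K$ has a representation whose nonzero weights are the elements of $R'$, each with multiplicity one.

For $c>0$, consider the eigenspace of $\xi$ for the eigenvalue $c$ in this representation. Let $d$ be its dimension. The elements $X_j$ in the definition of a critical pair act on it as Hermitian operators with sum $0$. The eigenvalues of $X_j$ are the nonzero numbers $\inner\beta{w_ja_j}$, with $\beta\in R'$ and $\inner\beta\xi=c$. Let $n_j^+$ and $n_j^-$ count the positive and the negative ones.

The three positive spectral subspaces have intersection $0$, because $\sum X_j=0$. Hence $\sum_jn_j^-\geq d$. Likewise $\sum_jn_j^+\geq d$, and so
\begin{equation}\label{eq:count}
\Big|\sum_j(n_j^+-n_j^-)\Big|\leq d .
\end{equation}
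Multiplying by $c/2$ and summing over $c$ gives the assertion.
\end{proof}

Put $T_s=T+s(\rho_k,\rho_k,\rho_k)$, so that $T_1=\wt T$.

\begin{Prop}\label{prop:path}
Let $0<\eps\leq1$. Then $\Theta(a)=\cI(T)$ for all generic $a$ near $T_\eps$.
\end{Prop}
\begin{proof}
Consider a thin convex neighborhood of the segment from $T_\eps$ to $T_1$ in $C_0^3$. Suppose that $(\xi,w)$ is critical at one of its points, close to $T_s$. Then $\inner\xi{\sigma_w(T_s)}$ is close to $0$. By Lemma \ref{lemma:count}, $|\inner\xi{\sigma_w(\wt T)}|$ is at most $(1-\eps)h_k(\xi)$ plus a small error. If the neighborhood is thin enough, this is less than $h_k(\xi)$. By Proposition \ref{prop:Theta} and Lemma \ref{lemma:start}(b), $\Theta$ has no jumps in the neighborhood. Its value there is $\cI(T)$ by Lemma \ref{lemma:start}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
We may assume that $R$ is irreducible. Let $T\notin\cH$. Then $T_\eps\notin\cH$ for small $\eps$, so $\cI(T)=0$ by Propositions \ref{prop:path} and \ref{prop:Theta}. Thus the rational function $f_T(q,t)$ vanishes at $t_\beta=q^{k_\beta}$, for all $0<q<1$ and all integers $k_{\rm short}\geq k_{\rm long}\geq1$. These points are Zariski dense, so $f_T=0$. Letting $q\to1$ gives the statement for Jacobi polynomials.
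\end{proof}

\subsection{The hypergeometric functions}
Now $k>0$ is arbitrary and $q=e^{-\eps}$. Let $P_\mu(e^{\lambda})$ be the result of replacing each $e^\nu$ by $e^{\inner\nu\lambda}$, and set
\[
\Phi_\mu(\lambda)=P_\mu(e^{\eps\lambda})/P_\mu(e^{\eps\rho_k^\vee}).
\]
The following kind of limit is known; compare \cite{RV,BG,MS}.

\begin{Lemma}\label{lemma:limit}
We have $|\Phi_\mu|\leq1$ on $i\fa$. If $\eps\to0$ and $\eps\mu\to x$, then $\Phi_\mu(\lambda)\to F_\lambda(x)$.
\end{Lemma}
\begin{proof}
The coefficients of $P_\mu$ are nonnegative, by the formula of Ram and Yip \cite{RY}. So $\Phi_\mu$ is the Laplace transform of a positive $W$-invariant measure on $\conv(W\eps\mu)$. Since $\Phi_\mu(\rho_k^\vee)=1$, the arithmetic--geometric mean inequality on each orbit shows that its mass is at most $1$.

Let $\lambda$ be a dominant weight of $R^\vee$, and let $P^\vee_\lambda$ be the Macdonald polynomial of $R^\vee$. Cherednik's duality theorem \cite{Cher} states that
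\[
\Phi_\mu(\lambda+\rho_k^\vee)=P^\vee_\lambda(e^{\eps(\mu+\rho_k)})/P^\vee_\lambda(e^{\eps\rho_k}).
\]
The right-hand side tends to $F_{\lambda+\rho_k^\vee}(x)$. Hence the Laplace transform of any weak limit of our measures agrees with $F_\bullet(x)$ at all the points $\lambda+\rho_k^\vee$. Both are entire functions bounded by $Ce^{|x||\mathrm{Re}\,\lambda|}$. They coincide by Carlson's theorem, applied to one variable at a time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $\phi\in C_c^\infty(\fa)^W$ be nonnegative, with integral $1$ and with support in the ball of radius $r$. Let $H$ be its Laplace transform. Put $H_\eps=c\,\eps^{\dim\fa}\sum_{\nu\in P}\phi(\eps\nu)e^\nu$, where $c$ is the covolume of $P$. By Poisson summation, $H_\eps(e^{\eps\lambda})\to H(\lambda)$ on $i\fa$. On the Voronoi cell of its period lattice, this function is $O((1+|\lambda|)^{-n})$ for every $n$, uniformly in $\eps$.

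Let $z$ have distance more than $r$ from $\cH(x,y)$. Choose $\mu_j\in P^+$ so that $\eps\mu_1,\eps\mu_2,\eps\mu_3$ tend to the dominant conjugates of $x,y,-z$. The polynomial $H_\eps$ is a combination of the $P_\nu$ with $|\eps\nu|\leq r$. By part (a), $H_\eps P_{\mu_3}$ is a combination of the $P_\kappa$ with $|\eps\kappa-\eps\mu_3|\leq r$. A second application of part (a) gives, for small $\eps$,
\begin{equation}\label{eq:four}
\CT\big[P_{\mu_1}P_{\mu_2}P_{\mu_3}H_\eps\Delta\big]=0 .
\end{equation}

Write \eqref{eq:four} as an integral in $\lambda$ over the Voronoi cell. Up to a constant, $\Delta(e^{\eps\lambda})$ is the density of $d\omega$ with $\Gamma$ replaced by $\Gamma_q$. It converges to that density. It is also bounded by a polynomial, uniformly in $\eps\leq1$. Indeed, the product formula for $\Gamma_q$ shows that $|\Gamma_q(s+iu)|/\Gamma_q(s)$ increases with $s>0$, which reduces the bound to integral $k$, where it is clear. Lemma \ref{lemma:limit} and dominated convergence now give
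\[
\int_{i\fa}F_\lambda(x)F_\lambda(y)F_{-\lambda}(z)H(\lambda)\,d\omega(\lambda)=0 .
\]
If the support of $f$ has distance more than $r$ from $\cH(x,y)$, we integrate in $z$ and obtain $\int\widehat f(\lambda)F_\lambda(x)F_\lambda(y)H(\lambda)\,d\omega(\lambda)=0$. As $r\to0$, $H$ tends boundedly to $1$. Thus $(\tau_xf)(y)=0$.
\end{proof}

\section{Reduction along a facet}\label{sec:facet}

\subsection{Filtered spaces}
Let $R$ be of type $A_{N-1}$. Weights are decreasing sequences of length $N$ modulo constant sequences. As points of $\fa$ they are normalized to have sum $0$. We recall some facts from \cite{Kl,KTW,Fu}.

A \emph{filtered space} is a finite-dimensional complex vector space with three decreasing filtrations indexed by $\mathbb R$. Its \emph{weights} are the jumps of the filtrations, counted with multiplicities. They form its \emph{type} $(a_1,a_2,a_3)$. Its \emph{degree} is the sum of all weights, and its \emph{slope} is the degree divided by the dimension. Subspaces and quotients carry the induced filtrations.

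A space is \emph{semistable} if no subspace has larger slope, and \emph{stable} if every proper nonzero subspace has smaller slope. It is \emph{polystable} if it is a direct sum of stable spaces of equal slopes. Three Hermitian matrices with scalar sum define a polystable space, through their spectral filtrations. A semistable space of type $a$ exists if and only if $a\in\cH$.

For filtered spaces $U,Q$, let $L$ be the space of linear maps $U\to Q$, and let $L_j$ consist of those which preserve the $j$-th filtration. We write $\Hom(U,Q)$ and $\Ext(U,Q)$ for the kernel and the cokernel of $L\to\bigoplus_jL/L_j$. The difference of their dimensions is
\[
e(U,Q)=\dim U\dim Q-\sum_j\#\{(x,x'):x>x'\},
\]
where $x$ and $x'$ run over the weights of the $j$-th filtrations of $U$ and $Q$.

Let $I=(I_1,I_2,I_3)$ be subsets of $\{1,\dots,N\}$ of cardinality $r$, $0<r<N$, with complements $\bar I_j$. Given a complete flag $(E_i)$ of $\C^N$, the $r$-planes $U$ for which $\dim(U\cap E_i)$ jumps at the $i\in I_j$ form a Schubert cell. Its codimension is $\#\{(i,i')\in I_j\times\bar I_j:i<i'\}$. If the three codimensions add up to $r(N-r)$ and the intersection number is positive, then Horn's inequality
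\[
\ell_I(a)=\sum_j\sum_{i\in I_j}a_{j,i}\leq0
\]
holds on $\cH^+$. If the intersection number is $1$, it defines a facet of $\cH^+$.

A point of $\cH$ is critical exactly when it is the spectrum of three Hermitian matrices with sum $0$ and a common proper invariant subspace. If three such matrices have no common invariant subspace, then their spectrum is an interior point of $\cH$, because the sum map on the product of their orbits is a submersion. This applies to $(\rho_1,\rho_1,\rho_1)$: take, in an irreducible representation of $\mathfrak{su}(2)$, three unit vectors with sum $0$.

\begin{Lemma}\label{lemma:inside}
Let $R$ be a product of systems of type $A$, let $k$ be a positive integer, and let $T\in\cH^+$. Then $\Theta(a)=\cI(T)$ for all generic $a\in\operatorname{int}\cH^+$ near $T$.
\end{Lemma}
\begin{proof}
Take a ball around $T$ which meets only walls passing through $T$. Its intersection with $\operatorname{int}\cH^+$ is convex and contains $T_\eps$ for small $\eps$. By Proposition \ref{prop:path}, it is enough to show that $\Theta$ has no jumps there.

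Suppose that $(\xi,w)$ contributes to a jump at a point $a$ of this set. The pair is critical at $a$, and $\inner\xi{\sigma_w(T)}=0$. By Lemma \ref{lemma:start}(b), equality must hold in Lemma \ref{lemma:count}. The edge $\xi$ belongs to one factor of $R$. It defines a decomposition $\C^N=U\oplus Q$ invariant under the $X_j$, and the eigenspace in Lemma \ref{lemma:count} is the space $L$ of linear maps $U\to Q$.

Equality in \eqref{eq:count} means that $\sum n_j^-=d$, possibly after interchanging $U$ and $Q$. So the three positive spectral subspaces $L_j$ have intersection $0$, and their codimensions add up to $\dim L$. They are the tangent spaces at $U$ of the Schubert cells through $U$ for the spectral flags of the $X_j$. Hence these cells meet transversally at $U$, and their intersection number is positive. The corresponding Horn inequality is an equality at $a$. This is impossible at an interior point.
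\end{proof}

\subsection{The reduction formula}
For $1\leq i\leq N$, let $\chi_{j,i}$ be the number of indices larger than $i$ which lie in the other part of the partition $I_j\cup\bar I_j$. Define triples of weights of $A_{r-1}$ and $A_{N-r-1}$ by
\[
T^I_k=(\mu_{j,i}+k\chi_{j,i})_{i\in I_j},\qquad T^{\bar I}_k=(\mu_{j,i}+k\chi_{j,i})_{i\in\bar I_j}\qquad(j=1,2,3).
\]

\begin{Prop}\label{prop:reduction}
Let $I$ have intersection number $1$, and let $T\in\cH^+$ be a triple of weights with $\ell_I(T)=0$. For every integer $k\geq1$ there is a special function $u$ such that, for $t=q^k$,
\[
\cI(T)=u(q)\,\cI(T_k^I)\,\cI(T_k^{\bar I}).
\]
\end{Prop}
\begin{proof}
Choose a point $b\in C_0^3$ of the facet $\ell_I=0$, close to $T$ and on no other wall. By Lemma \ref{lemma:inside} and Proposition \ref{prop:Theta}, $\cI(T)$ is the jump of $\Theta$ at $b$. We compute it from \eqref{eq:jump}, using the functions of Theorem \ref{thm:Chalykh}.

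\emph{Step 1: the leading terms.} Let $\xi$ be the dominant edge with $W_\xi=S_{N-r}\times S_r$. Let $v_j$ move the coordinates indexed by $\bar I_j$ to the first places and those indexed by $I_j$ to the last places, keeping their order. Then $\inner\xi{\sigma_v(a)}$ is a negative multiple of $\ell_I(a)$. The pairs in \eqref{eq:jump} are the $\binom Nr$ simultaneous $W$-conjugates of $(\xi,v)$. We treat $(\xi,v)$; the others give the same value, since $G_{gw}=gG_w$ for $g\in W$.

The codimensions add up to $r(N-r)$, so $\inner\xi{\sigma_v(\wt T)}=h_k(\xi)$. By Lemma \ref{lemma:A}(c), $A^-_{\xi,v}=0$, and only the terms of highest degree in the direction $\xi$ contribute to $A^+_{\xi,v}$.

The highest part of $v_j\psi_j$ is supported in $v_j\wt\mu_j+\conv(W_\xi\rho_{k-1})$, and it satisfies (ii) for the roots in $R_\xi$. After projection to $\xi^\perp$, it is therefore a vertex coefficient of $\psi_j$ times a Baker--Akhiezer function for $R_\xi$. The three weights of these functions form the triple $T'=(T_k^{\bar I},T_k^I)$. The highest parts of $D$ and $\Delta$ are those of $R_\xi$, multiplied by monomials with special coefficients. Since $|W|=\binom Nr|W_\xi|$, we see that $\binom NrA^+_{\xi,v}$ is a special function $u$ times the admissible function attached to $T'$. Let $\Theta'$ be the corresponding function for $R_\xi$.

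It remains to show that $\Theta'(b')=\cI(T')$, where $b'=p_\xi(vb)$ is formed by the subsequences $b^{\bar I}$ and $b^I$.

\emph{Step 2: a ray without critical points.} A semistable space of type $b$ has a subspace in the closures of the three Schubert cells. Since $\ell_I(b)=0$, this subspace and its quotient $Q$ are semistable of slope $0$, with types $b^I$ and $b^{\bar I}$. Hence $b'\in\cH_\xi$. We claim that no point $b'+s\chi$, $s\geq0$, is critical for $R_\xi$.

Suppose that $b^I+s\chi$ is critical. Then there is a semistable space $U_1\oplus U_2$ of this type, with $U_1,U_2\neq0$. Give its three flags the weights $b^I$, and let $\deg$ and $e$ refer to these weights. The degree of a subspace $Y$ for the weights $\chi$ is
\begin{equation}\label{eq:chi}
(N-r)\dim Y-e(Y,Q).
\end{equation}
So semistability says that $\deg Y\leq s\,e(Y,Q)$ for all $Y$.

We show by induction on $\dim Y$ that $\deg Y\leq0$. If $\deg Y>0$, then $e(Y,Q)>0$, so there is a nonzero morphism $Y\to Q$. Its kernel has degree $\leq0$ by induction. The quotient of $Y$ by the kernel has degree at most that of the image, which is $\leq0$ because $Q$ is semistable. This is a contradiction.

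Since the total degree is $0$, it follows that $\deg U_1=0$. Thus $b$ lies on a second wall, contrary to its choice. The factor $b^{\bar I}+s\chi$ is treated by passing to dual spaces. This proves the claim.

The ray therefore stays in the interior of the cone for $R_\xi$. By Proposition \ref{prop:Theta}, $\Theta'$ is constant near the segment from $b'$ to $b'+k\chi$. The endpoint tends to $T'$ as $b\to T$. So $T'$ lies in the cone, and Lemma \ref{lemma:inside} gives $\Theta'(b')=\cI(T')$.
\end{proof}

\section{Proof of Theorem \ref{thm:Stanley}}\label{sec:proof2}

Part (a) follows from Theorems \ref{thm:classical}(a) and \ref{thm:main}(a). Indeed, $f^\lambda_{\mu\nu}(q,q)=c^\lambda_{\mu\nu}$, and $g^\lambda_{\mu\nu}(\alpha)$ is $\lim_{t\to1}f^\lambda_{\mu\nu}(t^\alpha,t)$ times a product of hook lengths. The rest of this section is devoted to (b).

For a triple $T$ of weights of $SL_N$, let $c(T)$ be the dimension of the space of invariants in the tensor product. By Theorem \ref{thm:classical}(a), $c(T)\neq0$ if and only if $T$ has integral slope and is the type of a semistable space.

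\subsection{Specialization and transposition}

\begin{Lemma}\label{lemma:Boyd}
Suppose that $c(T)=1$ and that $f_T(q,q^k)$ is special for every integer $k\geq1$. Then $f_T$ is cyclotomic.
\end{Lemma}
\begin{proof}
By the tableau formula \cite[VI.7]{M1} and unitriangularity, $f_T$ is a polynomial $p\in\Z[q,t]$ times a cyclotomic function. Also $p(0,0)=c(T)=1$. Each $p(q,q^k)$ has constant term $1$, and all its zeros are roots of unity. So it has Mahler measure $1$.

We use two theorems of Boyd \cite{B1,B2}. The Mahler measures of $p(q,q^k)$ tend to that of $p$. An integral polynomial of Mahler measure $1$ is, up to sign and a monomial, a product of cyclotomic polynomials in monomials $q^mt^n$ with $m,n\in\Z$. A factor with $mn<0$ would make $p$ vanish at the origin. Hence $p$ is cyclotomic.
\end{proof}

Suppose that $c(T)\neq0$, and normalize the $\mu_j$ to have last part $0$. We call the resulting slope $M$ the \emph{level} of $T$. The level is additive in $T$, and it is a positive integer unless $T=0$. The $\mu_j$ fit in an $N\times M$ rectangle, and $f_T=f^\lambda_{\mu_1\mu_2}$, where $\lambda$ is the complement of $\mu_3$ in this rectangle.

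The transposed partitions form a triple $T^{\rm tr}$ of weights of $SL_M$, of slope $N$, with $c(T^{\rm tr})=c(T)$. By Macdonald's duality \cite[VI.7]{M1}, $f_{T^{\rm tr}}(t,q)/f_T(q,t)$ is cyclotomic. So $f_T$ is cyclotomic if and only if $f_{T^{\rm tr}}$ is. The parts of the transpose of a sum of triples are the union of the parts of their transposes.

\subsection{Stable summands}
Let $c(T)=1$. By Theorem \ref{thm:classical}(b), the geometric invariant theory quotient of the product of the three partial flag varieties is a point. So there is a unique polystable space of type $T$. Write it as
\[
V_T=S_1^{n_1}\oplus\dots\oplus S_p^{n_p},
\]
with pairwise nonisomorphic stable $S_i$. The normal space to its orbit is $\Ext(V_T,V_T)$. By Luna's slice theorem \cite{Lu}, the group $\prod GL_{n_i}$ has no nonconstant polynomial invariants on this space. Hence the quiver with $\dim\Ext(S_i,S_j)$ arrows from $i$ to $j$ has no loops and no oriented cycles; compare \cite{DW}. In particular $\Ext(S_i,S_i)=0$, and we may number the summands so that $\Ext(S_1,S_j)=0$ for all $j$.

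Call two filtered spaces \emph{similar} if they have the same three partial flags, possibly with different weights. Call a stable space $S$ \emph{good} if $f_T$ is cyclotomic whenever $c(T)=1$ and $V_T$ is a sum of copies of one stable space similar to $S$.

\begin{Lemma}\label{lemma:summands}
If $c(T)=1$ and all the $S_i$ are good, then $f_T$ is cyclotomic.
\end{Lemma}
\begin{proof}
We use induction on $p$. The case $p=1$ is the definition. Let $p\geq2$, put $U=S_1^{n_1}$ and $r=\dim U$, and let $Q$ be the sum of the other summands. Then $\Hom(U,Q)=\Ext(U,Q)=0$.

Refine the filtrations of $V_T$ to complete flags, placing $Q$ before $U$ in each graded piece. Let $I$ be the position of $U$. The tangent spaces at $U$ of its Schubert cells are the spaces $L_j$, so the cells meet transversally in the isolated point $U$.

Let $U'$ be any point in the intersection of their closures. Its weights are termwise at least those of $U$. By semistability, $U'$ has the same type as $U$. Hence it is a sum of copies of the $S_i$. As $e(S_1,U')=e(S_1,U)=n_1$, it contains $U$, and so $U'=U$. Thus $I$ has intersection number $1$, and $\ell_I(T)=0$.

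Fix $k\geq1$ and apply Proposition \ref{prop:reduction}. As $q\to0$, each $\cI$ tends to the corresponding number $c$. The two new triples have nonzero $\cI$, so they have nonzero $c$ by part (a) of the theorem. It follows that $u(0)=\pm1$ and $c(T_k^I)=c(T_k^{\bar I})=1$.

We now identify their polystable spaces. On each of $U$ and $Q$, the numbers $\chi_{j,i}$ are nondecreasing functions of the weights. Adding $k\chi$ to the weights therefore gives similar spaces.

For $Y\subset S_1$, the degree for the weights $\chi$ is \eqref{eq:chi}. Here $\Ext(Y,Q)$ is a quotient of $\Ext(S_1,Q)=0$. So $e(Y,Q)\geq0$, with equality for $Y=S_1$.

For $Y\subset S_i$ with $i\geq2$, the degree for the weights $\chi$ is $2r\dim Y+e(U,Y)$. Here $\Hom(U,Y)=0$. So $e(U,Y)\leq0$, with equality for $Y=S_i$.

Hence all the $S_i$ remain stable, and $S_2,\dots,S_p$ keep equal slopes. The polystable spaces of $T_k^I$ and $T_k^{\bar I}$ are therefore $U$ and $Q$, with their new weights. By induction, $f_{T_k^I}$ and $f_{T_k^{\bar I}}$ are cyclotomic. Proposition \ref{prop:reduction} and Lemma \ref{lemma:Weyl} show that $f_T(q,q^k)$ is special. Since $k$ is arbitrary, Lemma \ref{lemma:Boyd} applies.
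\end{proof}

\begin{Lemma}\label{lemma:good}
Every stable space $S$ is good.
\end{Lemma}
\begin{proof}
We use induction on $n=\dim S$. Let $c(T)=1$ and $V_T=S^m$. If $n=1$, then $T=0$ and $f_T=1$. Let $n\geq2$. By transposition and Lemma \ref{lemma:summands}, it suffices to prove that each stable summand $E$ of $V_{T^{\rm tr}}$ is good. We may assume that $\dim E\geq2$.

The weights of $E$ are nonnegative multiples of $m$, and its slope is $mn$. Dividing them by $m$ gives a stable type $T_0$ of level at most $n$.

Let $X$ be the product of partial flag varieties in which $E$ lies. The sum of the spaces of sections of all line bundles on $X$ is a factorial ring. Since $SL(E)$ is connected and has no characters, the irreducible factors of a homogeneous invariant in this ring are homogeneous invariants.

As $\Ext(E,E)=0$, the orbit of $E$ is open in $X$. Hence each multiple of $T_0$ has at most one invariant section up to scalars, and $T_0$ has exactly one, say $s_0$. The semistable set for $T_0$ is $\{s_0\neq0\}$. Its quotient is a point and $E$ is stable, so this set is the orbit of $E$. No nonzero invariant section vanishes on that orbit. It follows that every irreducible invariant section divides $s_0$.

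The section $s_0$ is not irreducible. Indeed, $E$ has at least two nontrivial flags, and it stays stable under small changes of its weights. So there are invariant sections whose types are not proportional to $T_0$. We conclude that every irreducible invariant section has level less than $n$.

Now let $c(T^\circ)=1$ and $V_{T^\circ}=(E^\circ)^d$, with $E^\circ$ stable and similar to $E$. Factor an invariant section for the type of $E^\circ$, and repeat all weights $d$ times. This writes $T^\circ$ as a sum of triples $\Omega_i$ with $c(\Omega_i)\neq0$, each of level less than $n$. The transposes $\Omega_i^{\rm tr}$ are the types of polystable spaces of dimension less than $n$, all of slope $d\dim E$. The direct sum of these spaces has type $(T^\circ)^{\rm tr}$, so it is the polystable space of this triple. Its stable summands are good by induction. By Lemma \ref{lemma:summands} and transposition, $f_{T^\circ}$ is cyclotomic. Hence $E$ is good.
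\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:Stanley}(b)]
By Lemmas \ref{lemma:summands} and \ref{lemma:good}, $f^\lambda_{\mu\nu}=\prod(1-q^mt^n)^{e_{mn}}$. Since $f^\lambda_{\mu\nu}(q,q)=1$, we have $\sum e_{mn}=0$. The Jack limit is therefore $\prod(m\alpha+n)^{e_{mn}}$. Multiplying by the hook lengths shows that $g^\lambda_{\mu\nu}$ is a product of the same form. It lies in $\Z[\alpha]$ by \cite{KS}, so the denominators cancel. Gauss's lemma completes the proof.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{Ex}
Let $N=4$ and $I_1=I_2=I_3=\{1,3,4\}$. The Schubert varieties are three planes in the dual projective $3$-space, so the intersection number is $1$. The equation $\ell_I(T)=0$ says that $\mu_{1,2}+\mu_{2,2}+\mu_{3,2}$ is the slope of $T$. On this facet, for $t=q^k$, Proposition \ref{prop:reduction} expresses $\cI(T)$ as a special function times the integral for the $SL_3$-triple
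\[
(\mu_{j,1}+k,\ \mu_{j,3},\ \mu_{j,4}),\qquad j=1,2,3 .
\]
The classical rule of \cite{KTT,DW} has no shift by $k$. The limit $q\to0$ shows that the shift does not change the Littlewood--Richardson coefficient.
\end{Ex}

\begin{Ex}
Outside type $A$, the cone $\cH$ cannot be replaced by the support of the tensor product multiplicities. Let $R=B_2$ and $\lambda=\mu=\nu=(1,0)$. For $k=1$ the coefficient vanishes, because the representation $\C^5$ of $SO(5)$ does not occur in $\C^5\otimes\C^5$. For $k_{\rm short}=1$ and $k_{\rm long}=0$, the Jacobi polynomial of weight $\mu$ is the sum of the characters of the two three-dimensional representations of $SO(3)\times SO(3)$. The integral of its cube is $2$. Hence the coefficient is nonzero for generic $k$.
\end{Ex}

\end{document}
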